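\documentclass[10pt]{amsproc}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}

\title[Palis' conjecture for self-similar Cantor sets]
{Palis' conjecture for sums of self-similar Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Palis' conjecture for affine Cantor sets. Fix the numbers of contractions, and consider the pairs $K,K'$ of self-similar Cantor sets with $\dim K+\dim K'>1$. For an open dense set of such pairs, of full Lebesgue measure, $K+rK'$ contains an interval for every $r\neq0$. The same holds among homogeneous Cantor sets and among middle-$\alpha$ Cantor sets. Moreover, for \emph{every} pair with $\dim K+\dim K'>1$, the set $K+rK'$ contains an interval for all $r$ outside a set of Hausdorff dimension less than $1$.
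\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Sums of two Cantor sets}
Motivated by homoclinic bifurcations, Palis \cite{Pa,PT} conjectured that the sum of a generic pair of dynamically defined Cantor sets either is a null set or contains an interval. The first alternative holds when the Hausdorff dimensions add up to less than $1$. When they add up to more than $1$, Moreira and Yoccoz \cite{MY} proved that the second holds for generic nonlinear Cantor sets. Their perturbations use an unbounded number of parameters, and the affine case has remained open; see \cite{GLW} for its recent status.

For affine Cantor sets, positivity of the measure is well understood. Solomyak \cite{So} proved it for typical pairs of middle-$\alpha$ sets. Shmerkin and Solomyak \cite{SS} showed that if $\dim K+\dim K'>1$, then $K+rK'$ has positive measure for all $r$ outside a set of dimension zero. Results for every $r\ne0$, under hypotheses on the contraction ratios, are in \cite{Sh14,JS}. Intervals are known to exist for thick Cantor sets \cite{Ne}, for randomly perturbed constructions \cite{DSSS}, and after perturbations with many parameters, by work of Takahashi \cite{T1,T2}. Here we obtain intervals with no additional parameters.

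\subsection{Self-similar Cantor sets and main results}
Hausdorff dimension is denoted by $\dim$.

\begin{dfn}
A \emph{system} is a family $\F=\{f_i(x)=\lambda_ix+t_i\}_{i=1}^m$ with $m\ge2$ and $0<|\lambda_i|<1$, such that the $f_i$ map the convex hull of the attractor $K=\bigcup_if_i(K)$ to pairwise disjoint intervals. We call $K$ a \emph{self-similar} (or \emph{affine}) \emph{Cantor set}. The system is \emph{homogeneous} if all $\lambda_i$ equal the same positive number. Systems of $m$ maps form an open set $\mathcal S_m\subset\R^{2m}$.
\end{dfn}

For a pair of systems $\F,\F'$ with attractors $K,K'$, we write $s=\dim K+\dim K'$. Our first result applies to every pair.

\begin{thm}\label{thm1}
If $s>1$, there is a set $E\subset\R$ with
\[
\dim E\le 1-\frac{s-1}{7}
\]
such that $K+rK'$ is the closure of its interior for every $r\notin E$.
\end{thm}

\begin{dfn}
A pair $(\F,\F')\in\mathcal S_m\times\mathcal S_{m'}$ is \emph{robust} if, for all pairs in some neighborhood of it, the attractors $\widetilde K,\widetilde K'$ are such that $\widetilde K+r\widetilde K'$ contains an interval for every $r\neq0$.
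\end{dfn}

The next theorem is Palis' conjecture for affine Cantor sets, with genericity in both the topological and the measure-theoretic sense.

\begin{thm}\label{thm2}
Fix $m,m'\ge2$. In $\{(\F,\F')\in\mathcal S_m\times\mathcal S_{m'}:s>1\}$, the robust pairs form an open dense set of full Lebesgue measure. The same is true within the set of homogeneous pairs with $s>1$.
\end{thm}

In fact a single parameter suffices.

\begin{thm}\label{thm3}
Let $\F_\tau,\F'_\tau$ be $C^1$ curves of systems, defined on an open interval, with ratios $\lambda_i(\tau),\lambda'_j(\tau)$. Suppose that at every $\tau$ we have $s(\tau)>1$ and
\[
\frac{d}{d\tau}\,\frac{\log|\lambda_i|}{\log|\lambda'_j|}\neq0\quad\text{for some } i,j.
\]
Then $(\F_\tau,\F'_\tau)$ is robust for all $\tau$ outside a relatively closed null set. If $s(\tau)\ge s_0$ for all $\tau$, this set has dimension at most $1-(s_0-1)/7$.
\end{thm}

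For example, let $C_a$ be the attractor of $\{ax,\ ax+1-a\}$, where $0<a<1/2$. Fix any $b$. Then $C_a+rC_b$ contains an interval for all $r\ne0$, for an open full measure set of those $a$ with $\dim C_a+\dim C_b>1$. There is also a version for the sum of a set with itself.

\begin{thm}\label{thm4}
In $\{\F\in\mathcal S_m:\dim K>1/2\}$, the systems for which $(\F,\F)$ is robust form an open dense set of full Lebesgue measure. For these systems, $K+K$ and $K-K$ contain intervals.
\end{thm}

The closest earlier result is the following.

\begin{thm}[Takahashi \cite{T2}]\label{old}
Let $s>1$, $\epsilon>0$ and $M>1$. There is a self-similar Cantor set $\widetilde K$, $\epsilon$-close to $K$, such that $\widetilde K+rK'$ contains an interval for all $r\in(M^{-1},M)$ outside a set of measure less than $\epsilon$.
\end{thm}

There, $K$ is first regenerated by a large number of maps, which are then moved independently. Theorem \ref{thm1} shows that one can take $\widetilde K=K$ and discard only a null set of $r$. Theorem \ref{thm2} obtains every $r\neq0$ by perturbing the original generators.

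\begin{rem}
The set $E$ in Theorem \ref{thm1} can be residual in $(0,\infty)$, even if the contraction ratios are multiplicatively independent. We use the resonances exploited in \cite{NPS}. Let $K=\frac13C_{1/4}$ and $K'=\frac12C_{1/3}$, so that $s>1$. For $r=3^q4^{-p}$ with $p,q\ge0$, we have $4^p(K+rK')\subset\mathbb Z+[0,5/6]$. For each $p_0$, such $r$ with $p\ge p_0$ are dense in $(0,\infty)$. Hence, for each interval $I$, the closed set $\{r>0:I\subset K+rK'\}$ is nowhere dense. We do not know whether $E$ can always be taken of dimension zero.
\end{rem}

\subsection{Structure of the paper}
Section \ref{recurrence} shows that a continuous density for the natural measures on the sumsets produces a recurrent set in the sense of \cite{MY}. Section \ref{outline} states the key proposition and deduces Theorems \ref{thm1}--\ref{thm3}. Its hypotheses are verified in Section \ref{construct}, using theorems of Shmerkin and of Erd\H os and Kahane. The key proposition is proved in Section \ref{key}, and Theorem \ref{thm4} in Section \ref{diagonal}.

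Section \ref{key} contains the new argument. It uses multiscale entropy in the manner of \cite{HS,Ho}, including Hochman's principle that approximate translation invariance forces uniformity at coarser scales, and randomly shifted partitions as in \cite{Va}. The projection theorems for uniformly perfect measures of directions in \cite{OS,CSWZ} are related in spirit, but we do not use them.

\section{Renormalizations and recurrent sets}\label{recurrence}

\subsection{Renormalizations}
For a word $u=i_1\cdots i_p$, let $f_u=f_{i_1}\circ\cdots\circ f_{i_p}$, and let $\lambda_u$ be its ratio. Define $f'_v,\lambda'_v$ in the same way. On $(\R\setminus\{0\})\times\R$ set
\[
T_{u,v}(r,t)=\Big(\frac{r\lambda'_v}{\lambda_u},\ \frac{t-f_u(0)-rf'_v(0)}{\lambda_u}\Big).
\]
Composing these operators concatenates the words. The set $f_u(K)+rf'_v(K')$ is an affine copy of $K+(r\lambda'_v/\lambda_u)K'$ contained in $K+rK'$.

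\subsection{Recurrent sets}
Following \cite{MY}, we call a compact set $\mathcal L\subset(\R\setminus\{0\})\times\R$ \emph{recurrent} if each of its points is mapped into the interior of $\mathcal L$ by some $T_{u,v}$ with $u,v$ nonempty.

\begin{lem}\label{rec}
A recurrent set for $(\F,\F')$ is recurrent for all nearby pairs. If $(r,t)$ lies in a recurrent set, then $t\in K+rK'$.
\end{lem}

\begin{proof}
By compactness, finitely many operators suffice, and they depend continuously on the pair. This gives the first claim. For the second, iteration gives arbitrarily long words $u,v$ for which $T_{u,v}(r,t)$ stays bounded. Thus $f_u(0)+rf'_v(0)\to t$, and $t\in K+rK'$.
\end{proof}

For a homogeneous pair, let $\mu,\mu'$ be the self-similar measures with equal weights. Let $\nu_r$ be the law of $x+ry$, where $(x,y)$ has law $\mu\times\mu'$.

\begin{prop}\label{stable}
Let $(\F,\F')$ be homogeneous. Suppose that $\nu_r$ has a density $h(r,\cdot)$ for all $r>0$, and that $h$ is continuous on $(0,\infty)\times\R$. Then for every nearby pair, homogeneous or not, $\widetilde K+r\widetilde K'$ contains an interval for all $r>0$.
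\end{prop}

\begin{proof}
Let $a,b$ be the ratios. Choose $C$ so that $\nu_r$ is supported in $[-C,C]$ for $0<r\le2$, and put
\[
\mathcal L=\{(r,t):a^2\le r\le2,\ h(r,t)\ge1/(16C)\}.
\]
This set is compact. Its fiber over each $r\in[a^2,2]$ contains an interval, because $\max_th(r,t)\ge1/(2C)$.

Let $(r,t)\in\mathcal L$. For large $q$, choose $p$ with $rb^q/a^p\in[a,1]$. By self-similarity, $a^ph(r,t)$ is the average of $h(T_{u,v}(r,t))$ over all words with $|u|=p$, $|v|=q$. A nonzero term corresponds to a piece of $\nu_r$ supported within distance $2Ca^p$ of $t$. So the proportion of nonzero terms is at most
\[
\nu_r([t-2Ca^p,t+2Ca^p])\le8Ca^ph(r,t),
\]
by continuity, if $q$ is large. Some term is therefore at least $1/(8C)$, and $\mathcal L$ is recurrent.

By Lemma \ref{rec}, the conclusion holds for $r\in[a^2,2]$. For a nearby pair, any $r>0$ is moved into $[a^2,2]$ by a renormalization. The conclusion follows for all $r>0$.
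\end{proof}

\subsection{Homogeneous subsystems}\label{sub}
We use the reduction of Peres and Shmerkin \cite{PSh}. Let $d=\dim K$, so that $\sum_i|\lambda_i|^d=1$. Take even integers $n_i=2n|\lambda_i|^d+O(1)$. The maps $f_u$, where $u$ contains each letter $i$ exactly $n_i$ times, form a homogeneous system with ratio $\prod_i|\lambda_i|^{n_i}$. Its attractor lies in $K$, and by Stirling's formula its dimension tends to $d$ as $n\to\infty$. For fixed $n_i$, this subsystem depends smoothly on $\F$.

\section{Outline of the proof of the main theorems}\label{outline}

\subsection{Homogeneous families}
From now on $\log=\log_2$, and a dot denotes $d/d\tau$. Consider homogeneous systems $\F_\tau,\F'_\tau$, $\tau\in\T$, with alphabets $\mathcal A,\mathcal A'$ and ratios $a=a(\tau)$, $b=b(\tau)$. We treat two cases together.
\begin{itemize}
\item[(A)] $\T$ is a single point. Passing to iterates, which does not change $\mu$ or $\mu'$, we assume that either $a=b$ or $\log a/\log b$ is irrational.
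\item[(B)] $\T$ is a compact interval, the systems are $C^1$ in $\tau$, and the derivative of $\log a/\log b$ never vanishes.
\end{itemize}
We assume $s_0:=\min_\T s(\tau)>1$ and put $\beta_0=(8-s_0)/7\in(6/7,1)$. We write $\nu_{\tau,r}$ for the measure $\nu_r$ of the pair $(\F_\tau,\F'_\tau)$.

\begin{thm}\label{density}
In case \textup{(A)}, $\nu_{\tau,r}$ has a H\"older continuous density for all $r>0$ outside a set of dimension at most $\beta_0$. In case \textup{(B)}, for all $\tau$ outside a set of dimension at most $\beta_0$, the measure $\nu_{\tau,r}$ has a H\"older continuous density for every $r>0$, and the density is jointly continuous in $(r,t)$.
\end{thm}

\subsection{Outline of the proof}
For $n\ge0$ define
\[
p(n)=\Big\lfloor\frac n{\log(1/a)}\Big\rfloor,\qquad
q(n)=\Big\lfloor\frac n{\log(1/b)}\Big\rfloor,\qquad
r_n=r\,\frac{b^{q(n)}}{a^{p(n)}}.
\]
Then $a^{p(n)}\asymp b^{q(n)}\asymp2^{-n}$ and $a<r_n/r<1/b$. Fix a compact interval $R\subset(0,\infty)$. Write $\|\nu\|_{H^\alpha}^2=\int(1+|\xi|)^{2\alpha}|\widehat\nu(\xi)|^2\,d\xi$.

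\begin{dfn}
A set $X\subset\T\times R$ is \emph{regular} if the following hold with constants independent of $(\tau,r)\in X$ and $n\ge0$.
\begin{itemize}
\item[(U)] For every $\epsilon\in(0,1)$, we have $\nu_{\tau,r_n}([t-\delta,t+\delta])\le C_\epsilon\delta^{1-\epsilon}$ for all $t\in\R$ and $\delta>0$.
\item[(S)] For some $\alpha\in(0,1]$, we have $\|\nu_{\tau,r_n}\|_{H^\alpha}\le C(n+1)$.
\end{itemize}
\end{dfn}

A probability measure is \emph{$\beta$-Frostman} if it gives each interval $I$ mass at most $C|I|^\beta$. The following is proved in Section \ref{construct}.

\begin{prop}\label{regular}
Let $\beta>\beta_0$. Let $\varrho$ be a $\beta$-Frostman measure on $R$ in case \textup{(A)}, or on $\T$ in case \textup{(B)}. There is a Borel set $\Gamma$ with $\varrho(\Gamma)>0$ such that $\T\times\Gamma$, respectively $\Gamma\times R$, is regular.
\end{prop}

Put $\phi_k(t)=2^k\max(0,1-2^k|t|)$ and $\psi_k=\phi_{k+1}-\phi_k$. Here is the key proposition.

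\begin{prop}\label{keyprop}
Let $X$ be regular and $\beta>\beta_0$. There is $\epsilon>0$ such that, for all large $k$, the set
\[
X_k=\{(\tau,r)\in X:\|\nu_{\tau,r}*\psi_k\|_\infty>2^{-\epsilon k}\}
\]
has a cover $\{V_i\}$ with $\sum_i(\operatorname{diam}V_i)^\beta\le2^{-\epsilon k}$.
\end{prop}

Informally, the reason is as follows. If $|\nu_{\tau,r}*\psi_k(t)|$ is large, then many renormalizations of $(r,t)$ land in a small set, and this set depends only on the leading digits of the parameter. The renormalized position therefore has deficient entropy. If many parameters behave in this way, the parameter still has entropy after the position and the end of the word are revealed. By the chain rule, the position is almost independent of most digits of the parameter. Comparing two renormalizations shows that the law of the position is then almost invariant under a small translation. This contradicts the deficiency.

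\begin{proof}[Proof of Theorem \ref{density}]
In case (B), call $\tau$ \emph{good} if for some $\epsilon>0$ and all large $k$ we have $\sup_{r\in R}\|\nu_{\tau,r}*\psi_k\|_\infty\le2^{-\epsilon k}$. In case (A), define good $r\in R$ in the same way, without the supremum. The remaining parameters form a Borel set. If its dimension exceeded $\beta_0$, it would carry a $\beta$-Frostman measure $\varrho$ with $\beta>\beta_0$. Propositions \ref{regular} and \ref{keyprop} and the Borel--Cantelli lemma show that $\varrho$-almost every point of $\Gamma$ is good. This is a contradiction.

For a good parameter, $\nu_{\tau,r}*\phi_k$ converges uniformly at an exponential rate. These functions are $C4^k$-Lipschitz, so the limit is a H\"older density. In case (B) they are jointly continuous in $(r,t)$, and the convergence is uniform on $R\times\R$. Finally, exhaust $(0,\infty)$ by countably many intervals $R$.
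\end{proof}

\subsection{Proofs of Theorems \ref{thm1}, \ref{thm2} and \ref{thm3}}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $E_1$ be the set of $r$ for which $K+rK'$ has empty interior. Apply case (A) of Theorem \ref{density} to the subsystems of Section \ref{sub}, for $(K,K')$ and for $(K,-K')$. Letting $n\to\infty$ gives $\dim E_1\le(8-s)/7$. Put $E=\bigcup_{u,v}(\lambda_u/\lambda'_v)E_1$. For $r\notin E$, every piece $f_u(K)+rf'_v(K')$ contains an interval, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Fix $\tau_0$. Take subsystems as in Section \ref{sub}, with ratios $a,b$, whose dimensions at $\tau_0$ add up to nearly $s(\tau_0)$. Let $x_i$ and $x'_j$ be the logarithmic derivatives of $\log(1/|\lambda_i|)$ and $\log(1/|\lambda'_j|)$ at $\tau_0$. By hypothesis $x_i\ne x'_j$ for some $i,j$.

The logarithmic derivative of $\log(1/a)$ is the average of the $x_i$ with weights $n_i\log(1/|\lambda_i|)$, and similarly for $b$. If the two averages are equal, then one of $x_i,x'_j$ differs from their common value. Adding $2$ to the corresponding letter count makes the averages different. So the subsystems are in case (B) on a neighborhood of $\tau_0$.

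Apply Theorem \ref{density} and Proposition \ref{stable} to them, and again with $-K'$ in place of $K'$. Since the subsystems depend continuously on the systems, $(\F_\tau,\F'_\tau)$ is robust for $\tau$ near $\tau_0$, outside a set of dimension at most $(8-s(\tau_0))/7+\epsilon$. Here $\epsilon>0$ is arbitrary and the neighborhood depends on it. Cover the interval by countably many such neighborhoods. Robustness is an open condition by definition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Apply Theorem \ref{thm3} on each segment along which only $\lambda_1$ varies, and use Fubini's theorem. For homogeneous pairs, vary the common ratio of $\F$ instead. An open set of full measure is dense.
\end{proof}

\section{Construction of regular sets}\label{construct}

\subsection{Two known results}
The first is due to Shmerkin \cite{Sh19}. Part (i) is his Theorem 1.11, whose conclusion is uniform in the scaling, applied as in his Theorem 7.2 and combined with his Lemma 1.7. Part (ii) is a case of his Theorem 6.2.

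\begin{thm}\label{shm}
Consider a homogeneous pair with ratios $a,b$ and $s>1$, and let $\epsilon\in(0,1)$.
\begin{itemize}
\item[(i)] If $\log a/\log b$ is irrational, then $\nu_r([t-\delta,t+\delta])\le C\delta^{1-\epsilon}$ for all $t,\delta$, uniformly for $r$ in compact subsets of $(0,\infty)$.
\item[(ii)] Let $a=b$ and fix $r$. Suppose that for some $A$ and infinitely many $n$, the numbers $f_u(0)+rf'_v(0)$ given by distinct pairs $(u,v)$ with $|u|=|v|=n$ are at least $a^{An}$ apart. Then the same bound holds for $\nu_r$.
\end{itemize}
\end{thm}

The second is the Erd\H os--Kahane theorem, in the form of \cite[Proposition 2.3]{Sh14}.

\begin{thm}\label{ek}
There is a set $E_0\subset(0,1)$ of dimension zero with the following property. If a homogeneous system has ratio outside $E_0$, then $|\widehat\mu(\xi)|\le C(1+|\xi|)^{-\gamma}$ for some $C,\gamma>0$.
\end{thm}

We also use the standard fact that a $d$-Frostman measure $\nu$ satisfies
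\begin{equation}\label{avg}
\int_{|\xi|\le\Xi}|\widehat\nu(\xi)|^2\,d\xi\le C\,\Xi^{1-d}\qquad(\Xi\ge1).
\end{equation}

\subsection{Proof of Proposition \ref{regular}}
It suffices to prove (U) and (S) at $\varrho$-almost every parameter, with constants depending on that parameter (and, in case (B), uniform in $r\in R$). Indeed, only countably many exponents $\epsilon,\alpha$ need be considered, and the best constants are measurable. So we can bound all of them on a set $\Gamma$ of positive measure.

\emph{Case \textup{(A)}.} If $\log a/\log b$ is irrational, (U) is Theorem \ref{shm}(i). If $a=b$, then $r_n=r$. The difference between two of the numbers in Theorem \ref{shm}(ii) has the form $x+ry$ with $\max(|x|,|y|)\ge C^{-1}a^n$. For $A>1$ and large $n$, the $r\in R$ with $|x+ry|<a^{An}$ lie in an interval of length $Ca^{(A-1)n}$. There are at most $C^n$ differences. For large $A$, the Borel--Cantelli lemma gives the separation hypothesis, and hence (U), for $\varrho$-almost every $r$.

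For (S) we use the usual estimate for exceptional projections (see \cite{PSc}). Let $d=\dim K$ and $d'=\dim K'$. We have $|\widehat{\mu'}|^2\le C|\widehat{\mu'}|^2*|\widehat g|$, where $g$ is a smooth cutoff equal to $1$ on $K'$. Together with \eqref{avg} and the Frostman condition, this gives
\[
\int|\widehat{\mu'}(r_n\xi)|^2\,d\varrho(r)\le C|\xi|^{1-d'-\beta}\qquad(|\xi|\ge1),
\]
uniformly in $n$. Apply \eqref{avg} to $\mu$ and sum over dyadic ranges of $\xi$. We get $\int\|\nu_{\tau,r_n}\|_{H^\alpha}^2\,d\varrho(r)\le C$ whenever $0<2\alpha<d+d'+\beta-2$. Such $\alpha$ exist since $\beta>\beta_0>2-s_0$. Hence $\sum_n(n+1)^{-2}\|\nu_{\tau,r_n}\|_{H^\alpha}^2$ is finite almost everywhere, which gives (S).

\emph{Case \textup{(B)}.} We use the splitting of digits from \cite{Sh14,SS}. Fix an integer $\ell$ with $(1-1/\ell)s_0>1$. At each $\tau$, one of $\dot a,\dot b$ is nonzero. So outside a set of $\tau$ of dimension zero, $\log a/\log b$ is irrational and one of $a^\ell,b^\ell$ lies outside $E_0$. Say $a^\ell\notin E_0$; the other case is symmetric. Theorem \ref{shm}(i) gives (U).

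Write $\mu=\mu_1*\mu_2$, where $\mu_1$ uses every $\ell$-th digit and $\mu_2$ uses the others. Both are translates of equal-weight measures of homogeneous systems with ratio $a^\ell$, and $\mu_2$ has dimension $(1-1/\ell)\dim K$. Theorem \ref{shm}(i) applies to the pair $\mu_2,\mu'$. So by \eqref{avg},
\[
\int_{|\xi|\le\Xi}|\widehat{\mu_2}(\xi)\widehat{\mu'}(r\xi)|^2\,d\xi\le C_\epsilon\Xi^\epsilon
\]
for every $\epsilon>0$, uniformly for $r$ in compact subsets of $(0,\infty)$. Theorem \ref{ek}, applied to $\mu_1$, now gives (S) for every $\alpha<\min(\gamma,1)$. \qed

\section{Proof of the key proposition}\label{key}

\subsection{Notation and two estimates}
We may assume $\beta<1$. With $\alpha$ from (S), put
\[
\sigma=(\beta-\beta_0)/2,\qquad\kappa=\sigma/100,\qquad\eta=\alpha\sigma/200.
\]
We will choose large integers $L,m,M$ and then a small $\epsilon>0$, in this order. After that $k\to\infty$, and $o(1)$ refers to this limit. Constants denoted by $C$ or $C_0,C_1,\dots$, and implied constants, do not depend on $L,m,M,\epsilon,k$. Set
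\begin{gather*}
j=\lfloor\kappa k\rfloor,\qquad N=k-j,\qquad J=3j,\\
n_0=\lfloor N/8\rfloor,\qquad i_0=2J,\qquad i_1=N-n_0.
\end{gather*}

Cut $\T$ into $O(N)$ intervals $\T_0$ of length at most $1/N$. Then sort the parameters by the values of $p(n),q(n)$ for $n\le N$. This divides $X$ into $O(N^5)$ \emph{pieces}. Fix a piece and a value $\tau_0$ occurring in it, and write $s=s(\tau_0)$. The integers $p(n),q(n)$ are now fixed, and $a^{p(n)}\asymp b^{q(n)}\asymp2^{-n}$ on all of $\T_0$ for $n\le N$. On $\T_0\times R$ we use the coordinates
\[
\theta=(\theta_1,\theta_2)=(\ln r,\ N(\tau-\tau_0)).
\]
In case (A) we have $\theta_2=0$, and derivatives in $\tau$ or $\theta_2$ are to be ignored.

Let $W_n=\mathcal A^{p(n)}\times\mathcal A'^{q(n)}$, so that $|W_n|\asymp2^{sn}$. For $w=(u,v)$, put $F_w(\theta)=f_u(0)+rf'_v(0)$, and let $w^{(n)}\in W_n$ be the truncation of $w$ to level $n$. Then $|F_w-F_{w^{(n)}}|\le C2^{-n}$. Let $\nu_\theta^n$ be the law of $a^{p(n)}x+rb^{q(n)}y$ under $\mu\times\mu'$. It is a rescaled copy of $\nu_{\tau,r_n}$, and
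\begin{equation}\label{ss}
\nu_\theta=\frac1{|W_n|}\sum_{w\in W_n}\delta_{F_w(\theta)}*\nu_\theta^n.
\end{equation}

\begin{lem}\label{count}
Let $\theta$ belong to the piece, $n\le n'\le N$, and $z\in W_n$. Let $I$ be an interval of length $O(2^{-n'})$. For every $\epsilon\in(0,1)$, at most $C_\epsilon2^{(s-1+\epsilon)(n'-n)}$ words $w\in W_{n'}$ satisfy $w^{(n)}=z$ and $F_w(\theta)\in I$.
\end{lem}

\begin{proof}
Each such word contributes mass $\asymp2^{-s(n'-n)}$ to $\nu_{\tau,r_n}$, within one common interval of length $O(2^{n-n'})$. Apply (U).
\end{proof}

In case (B) the function
\[
\omega(\tau)=\frac{\dot b}{b\log(1/b)}-\frac{\dot a}{a\log(1/a)}
\]
is a constant multiple of the logarithmic derivative of $\log a/\log b$. So it is continuous and bounded away from zero. In case (A) put $\omega=1$. Define the linear form
\[
\pi_n(\theta)=\theta_1+\omega(\tau_0)\frac nN\,\theta_2.
\]
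For words $w=(u,v)$ and $w'=(u',v')$ of the same level, write
\[
\Delta_1=f_u(0)-f_{u'}(0),\qquad\Delta_2=f'_v(0)-f'_{v'}(0),\qquad D=F_w-F_{w'}=\Delta_1+r\Delta_2.
\]

\begin{lem}\label{diff}
Suppose that $w,w'$ agree at level $n\le N$. On $\T_0\times R$, the functions $\Delta_1$, $r\Delta_2$, $D$ and their $\theta$-gradients are $O(2^{-n})$, and
\begin{equation}\label{grad}
\nabla D=r\Delta_2\nabla\pi_n+O(|D|)+o(2^{-n}).
\end{equation}
If $w,w'$ differ at level $n'\le N$, then $\max(|\Delta_1|,|\Delta_2|)\ge C^{-1}2^{-n'}$.
\end{lem}

\begin{proof}
The functions $a^{-p(n)}\Delta_1$ and $b^{-q(n)}\Delta_2$ have bounded $C^1$ norm in $\tau$. This gives the upper bounds. We have $\partial_{\theta_1}D=r\Delta_2$, and, since $\Delta_1=D-r\Delta_2$,
\[
N\partial_{\theta_2}D=p(n)\frac{\dot a}a\Delta_1+q(n)\frac{\dot b}b\,r\Delta_2+O(2^{-n})
=n\,\omega(\tau)\,r\Delta_2+O(N|D|+2^{-n}).
\]
As $\omega(\tau)=\omega(\tau_0)+o(1)$, we obtain \eqref{grad}. For the last claim, note that $\Delta_1=f_u(x)-f_{u'}(x)$ for any $x\in K$. By the separation of the system, if $u\ne u'$ have a common prefix of length exactly $p$, then $|\Delta_1|\asymp a^p$. The same holds for $\Delta_2$.
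\end{proof}

\subsection{Crowded parameters}
Let $C_0$ be a large constant. Call $\theta$ \emph{crowded} if some interval of length $2^{-N}$ contains $F_w(\theta)$ for more than $C_0$ words $w\in W_{n_0}$.

\begin{lem}\label{crowd}
The crowded parameters of the piece are covered by $C2^{6n_0}$ sets of diameter at most $CN2^{-i_1}$ in the $(\tau,r)$-plane.
\end{lem}

\begin{proof}
Say that distinct words \emph{split at} $n$ if $n$ is the last level at which they agree. Suppose that $w,w'\in W_{n_0}$ split at $n$ and that $|D(\theta)|\le2^{-N}$. By Lemma \ref{diff}, $|\Delta_1|\asymp|\Delta_2|\asymp2^{-n}$. So the common prefixes of $u,u'$ and of $v,v'$ have lengths $p(n)+O(1)$ and $q(n)+O(1)$. The function $g=\ln|\Delta_1/\Delta_2|$ therefore satisfies
\[
|g(\tau)-\ln r|\le C2^{-i_1}\ \text{ at }\theta,\qquad\dot g=-n\omega+O(1)\ \text{ on }\T_0.
\]
This already proves the lemma in case (A).

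In case (B), let $C_1$ be large, and let $C_0$ bound the number of extensions of a word by $C_1$ levels. Among more than $C_0$ words, let $n$ be the least splitting level. Two of the words, $w$ and $w''$, agree at level $n+C_1$, and some third word $w'$ splits from $w$ at $n$. For the functions $g',g''$ of the pairs $(w,w')$ and $(w,w'')$, the derivative of $g'-g''$ has absolute value at least $1$ on $\T_0$. So this triple confines $\tau$ to an interval of length $C2^{-i_1}$, and then $r$ to an interval of length $CN2^{-i_1}$. There are at most $|W_{n_0}|^3\le C2^{6n_0}$ triples.
\end{proof}

The rest of the section proves the following.

\begin{prop}\label{few}
If $\epsilon$ is small and $k$ is large, then in each piece the uncrowded points of $X_k$ meet fewer than $2^{N-sn_0+\sigma N}$ dyadic $\theta$-squares of side $2^{-i_1}$.
\end{prop}

This implies Proposition \ref{keyprop}. Indeed, both $6n_0$ and $N-sn_0$ are at most $\beta_0i_1+C$, and $i_1\ge7N/8$. So the two covers, taken over all pieces, satisfy
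\[
\sum(\operatorname{diam}V)^\beta\le CN^62^{\sigma N-(\beta-\beta_0)i_1}\le CN^62^{-3\sigma N/4}\le2^{-\epsilon k}.
\]

\subsection{A random position with small entropy}
Suppose that Proposition \ref{few} fails. Choose a set $\Theta$ of uncrowded points of $X_k$ in one piece, lying in distinct dyadic squares of side $2^{-i_1}$, with
\begin{equation}\label{big}
|\Theta|\ge2^{N-sn_0+\sigma N}.
\end{equation}
Put $G_\theta=\nu_\theta^N*\psi_k$. This function is supported in $\{|y|\le C2^{-N}\}$. For $\theta\in\Theta$,
\begin{equation}\label{G}
\|G_\theta\|_\infty\le C_\epsilon2^{N+\epsilon j},\qquad\|G_\theta\|_1\le CN2^{-\alpha j}.
\end{equation}
The first bound follows from (U). For the second, rescale by $a^{-p(N)}$ and use (S), the Cauchy--Schwarz inequality, and $|\widehat{\psi_0}(x)|\le C\min(1,|x|)$.

For $\theta\in\Theta$, choose $t(\theta)$ with $|\nu_\theta*\psi_k(t(\theta))|>2^{-\epsilon k}$, and set
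\[
W(\theta)=\{w\in W_N:|G_\theta(t(\theta)-F_w(\theta))|\ge2^{N-\alpha j/2}\}.
\]
By \eqref{ss}, $\nu_\theta*\psi_k(t)$ is the average of $G_\theta(t-F_w(\theta))$ over $W_N$. By Lemma \ref{count}, the words outside $W(\theta)$ contribute at most $C_\epsilon2^{\epsilon N-\alpha j/2}$ at $t=t(\theta)$. This is less than $2^{-\epsilon k}/2$ if $\epsilon<\alpha\kappa/5$. The first bound in \eqref{G} then gives
\begin{equation}\label{many}
|W(\theta)|\ge2^{(s-1-2\epsilon)N}.
\end{equation}

Now let $\theta$ be uniform in $\Theta$ and, given $\theta$, let $w$ be uniform in $W(\theta)$. Put
\[
Y=t(\theta)-F_w(\theta),\qquad\text{so that }|Y|\le C2^{-N}.
\]
Let $\xi$ be uniform in $[0,1)$ and independent of all other choices. Write
\[
Y_{[l]}=\lfloor2^l(Y+\xi)\rfloor,\qquad\theta_{[i]}=(\lfloor2^i\theta_1\rfloor,\lfloor2^i\theta_2\rfloor).
\]
We use the notation $Z_{[l]}$ for other real random variables too. Shannon entropy and mutual information are denoted by $H$ and $I$. Given $\xi$, all random variables take finitely many values, so the choices made below can be made measurably.

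\begin{lem}\label{upper}
$H(Y_{[N+J]}\mid\xi,\theta_{[i_0]})\le(1-\alpha/6+o(1))J$.
\end{lem}

\begin{proof}
Fix $\theta^*\in\Theta$ in the square $\theta_{[i_0]}$. The function $\psi_k$ is $C4^k$-Lipschitz, and the point $a^{p(N)}x+rb^{q(N)}y$, with its digits fixed, is $C2^{-N}$-Lipschitz in $\theta$. So for $|y^*-Y|\le2^{-N-J}$,
\[
|G_\theta(Y)-G_{\theta^*}(y^*)|\le C4^k2^{-N-J}=C2^{N-j}.
\]
Thus the cell of $Y$ at level $N+J$ lies in $\{|G_{\theta^*}|\ge2^{N-\alpha j/2-1}\}$. By \eqref{G}, this set has measure at most $CN2^{-N-\alpha j/2}$. It contains at most $CN2^{J-\alpha j/2}$ such cells, and $J=3j$.
\end{proof}

We will contradict this bound.

\subsection{The entropy left in the parameter}
Let $\bar w$ be $w$ with its initial segment $w^{(n_0)}$ deleted. Let $\G_{l,i}$ be the $\sigma$-algebra generated by
\[
\xi,\quad\bar w,\quad Y_{[l]},\quad\theta_{[i]}.
\]
It increases with $l$ and with $i$. Write $\PP_{l,i}$ for conditional probability given $\G_{l,i}$, and $\mathsf H_{l,i}$ for entropy with respect to $\PP_{l,i}$. Thus $\EE\,\mathsf H_{l,i}(Z)=H(Z\mid\G_{l,i})$.

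A \emph{site} is a pair of integers $(l,i)$ with $N\le l<N+J$ and $i_0\le i<i_1$. The number of values of $i$ is between $N/2$ and $N$. Averages over all sites are denoted by $\langle\cdot\rangle$. To each site we attach the level
\[
n=l+M-i,\qquad\text{which satisfies }n_0\le n\le N-J/2.
\]
Put $e_{l,i}=\mathsf H_{l,i}(\theta_{[i+m]})\le2m$. We define two events in $\G_{l,i}$.
\begin{itemize}
\item The site is \emph{flat} if $\mathsf H_{l,i}(Y_{[l+M]})\ge(1-\eta)M$.
\item The site is \emph{thin} if $\PP_{l,i}(\pi_n(\theta)\in I)\ge1-\eta$ for some closed interval $I$ of length $2^{-i-m}$.
\end{itemize}

\begin{lem}\label{left}
For each $l$, the probability that none of the sites $(l,i)$ is flat is at most
\[
\frac2{m\sigma N}\sum_{i_0\le i<i_1}\EE[\one_{\{(l,i)\text{ not flat}\}}\,e_{l,i}]+o(1).
\]
\end{lem}

\begin{proof}
Fix $\xi$. The triple $(\theta,\bar w,Y_{[l]})$ confines $F_{w^{(n_0)}}(\theta)$ to an interval of length $2^{-N}$. Since $\theta$ is uncrowded, \eqref{big} and \eqref{many} show that each value of this triple has probability at most
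\[
C_02^{-s(N-n_0)-(\sigma-2\epsilon)N}.
\]
There are at most $C4^m2^{s(N-n_0)+5J}$ atoms of $\G_{l,i_0+m}$, and $5J\le\sigma N/5$. So the atoms of probability less than $2^{-s(N-n_0)-\sigma N/4}$ have total probability $o(1)$. On the other atoms, every value of $\theta$ has conditional probability at most $2^{-\sigma N/2}$, provided $\epsilon\le\sigma/10$.

Let $\iota_i$ be $-\log$ of the $\PP_{l,i}$-probability of the observed value of $\theta_{[i+m]}$. It is a sum of $m$ nonnegative one-digit terms. Each digit between levels $i_0+m$ and $i_1$ occurs in $m$ of the $\iota_i$, and $\theta_{[i_1]}$ determines $\theta$. Hence $\sum_i\iota_i\ge m\sigma N/2$ with probability $1-o(1)$. Since $\EE[\iota_i\mid\G_{l,i}]=e_{l,i}$, the lemma follows from Markov's inequality applied to $\sum_i\one_{\{(l,i)\text{ not flat}\}}\iota_i$.
\end{proof}

Thin sites carry little of this entropy, because the direction of $\pi_n$ changes with $n$.

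\begin{lem}\label{thin}
If $m$ is large, then $\langle\EE[\one_{\{\text{thin}\}}e_{l,i}]\rangle\le8\eta m$.
\end{lem}

\begin{proof}
Fix $i$. When $(l,i)$ is thin, let $S_l=\pi_n^{-1}(I)$ be a strip that witnesses this. Let $l_0$ be the first $l$ for which $(l,i)$ is thin, with $l_0=\infty$ if there is none. This is a stopping time, so $\PP(l_0<\infty,\ \theta\notin S_{l_0})\le\eta$.

Let $A_l\in\G_{l,i}$ be the event that $(l,i)$ is thin and $l_0\le l-\eta J$. On $A_l$, the strips $S_l$ and $S_{l_0}$ make an angle at least $C^{-1}\eta\kappa$. So their intersection meets at most $C_2=C_2(\eta,\kappa)$ dyadic squares of side $2^{-i-m}$. Therefore, on $A_l$,
\[
e_{l,i}\le1+\log C_2+2m\,\PP_{l,i}(\theta\notin S_l\cap S_{l_0}).
\]
It follows that $\EE[\one_{A_l}e_{l,i}]\le1+\log C_2+4\eta m\le5\eta m$ for large $m$. At most $\eta J+1$ values of $l$ satisfy $l_0\le l<l_0+\eta J$. They contribute at most $3\eta m$ to the average.
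\end{proof}

\subsection{A second word}
At a site with level $n$, choose $w'$ uniformly among the words of $W(\theta)$ that agree with $w$ at level $n$. The law of $(\xi,\theta,w,w')$ is symmetric in $w,w'$. Put $Y'=t(\theta)-F_{w'}(\theta)$. The function $D=F_w-F_{w'}$ is determined by $(\bar w,\bar w')$, since $n\ge n_0$. We have $D(\theta)=Y'-Y=O(2^{-N})$. As $n+i\ge N$, Lemma \ref{diff} gives
\begin{equation}\label{Dsmall}
|D|\le C2^{-N}\quad\text{at all points of $\T_0\times R$ in the square }\theta_{[i]}.
\end{equation}
Define
\begin{align*}
I_1&=I(Y_{[l+2M]};\,\theta_{[i+2M]}\mid\G_{l,i}),\\
I_2&=I(\bar w';\,Y_{[l+2M]},\theta_{[i+2M]}\mid\G_{l,i}),\qquad\zeta=(I_1+I_2)^{1/2}.
\end{align*}

\begin{lem}\label{partner}
If $L$ is large and $\epsilon$ is small, then
\begin{itemize}
\item[(i)] $\langle\PP(w,w'\text{ agree at level }n+L)\rangle\le2\eta$;
\item[(ii)] $\langle\zeta\rangle\le(8M\epsilon/\kappa)^{1/2}+o(1)$.
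\end{itemize}
\end{lem}

\begin{proof}
Let $\Phi(n)=H(w^{(n)}\mid\theta)$. By \eqref{many} and Lemma \ref{count},
\begin{equation}\label{Phi}
\Phi(N)\ge(s-1-2\epsilon)N,\qquad\Phi(n)\le(s-1+\epsilon)n+\log C_\epsilon.
\end{equation}

(i) Put $\epsilon_1=\eta(s_0-1)/8$. Given $(\theta,w^{(n)})$, the word $w^{(n+L)}$ takes at most $Q=C_{\epsilon_1}2^{(s-1+\epsilon_1)L}$ values, by Lemma \ref{count}; we may take $C_{\epsilon_1}\geq 1$. A law on $Q$ points with largest atom $P$ has entropy at most $1+(1-P)\log Q$. So the probability $P_n$ in (i) satisfies
\[
P_n\log Q\le1+\log Q-\Phi(n+L)+\Phi(n).
\]
The right side is nonnegative for all $0\le n\le N-L$, and
\[
\sum_{n=0}^{N-L}\big(\Phi(n+L)-\Phi(n)\big)\ge L\Phi(N)-CL^2.
\]
Choose $L$ with $1+\log C_{\epsilon_1}\le\epsilon_1L$, and let $\epsilon\le\epsilon_1$. Then
\[
\sum_nP_n\le\frac{4\epsilon_1N}{s_0-1}+o(N)\le\eta N.
\]
For fixed $l$, the map $i\mapsto n$ is injective, and (i) follows.

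(ii) Fix $l$. The entropy $H(Y_{[l+2M]}\mid\G_{l,i})$ is nonincreasing in $i$ and lies in $[0,2M]$, and $I_1$ is its decrement over $2M$ steps. Hence $\sum_iI_1\le4M^2$, and $\langle I_1\rangle=o(1)$.

Now fix $n$, and hence the law of $w'$. Given $\bar w$ and $\theta_{[i]}$, apply \eqref{Dsmall} and Lemma \ref{count} at a fixed point of $\Theta$ in the square $\theta_{[i]}$. This shows that $\bar w'$ takes at most $C_\epsilon2^{(s-1+\epsilon)(N-n)}$ values. On the other hand, $H(\bar w'\mid\xi,\theta,w)=\Phi(N)-\Phi(n)$. By \eqref{Phi}, the entropies
\[
H(\bar w'\mid\G_{l,\,l+M-n}),
\]
from the first site of level $n$ onward, lie in an interval of length $4\epsilon N$. They are nonincreasing in $l$, and $I_2$ is their decrement over $2M$ steps. So the sum of $I_2$ over the sites of level $n$ is at most $8M\epsilon N$. There are at most $N$ levels and at least $JN/2\ge\kappa N^2$ sites. Thus $\langle I_2\rangle\le8M\epsilon/\kappa$, and (ii) follows from the Cauchy--Schwarz inequality.
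\end{proof}

\subsection{Independence forces flatness}

\begin{lem}\label{main}
At a given site, let $\mathcal B$ be the event that the site is neither flat nor thin and that $w,w'$ differ at level $n+L$. If $M$ is large in terms of $L,m$, and $k$ is large, then
\[
\PP(\mathcal B)\le C\eta^{-1}2^{L+m}\big(2^{-\eta M}+2^M\zeta\big).
\]
\end{lem}

\begin{proof}
Write $\widehat Y=Y_{[l+2M]}$ and $\widehat\theta=\theta_{[i+2M]}$. Let $\mathcal K$ be generated by $\xi,\theta_{[i]},\bar w,\bar w'$, and let $\mathcal H$ be generated by $\mathcal K$ and $Y_{[l]}$. Equivalently, $\mathcal H$ is generated by $\G_{l,i}$ and $\bar w'$. So $\mathcal B\in\mathcal H$. Fix a point $\theta^*\in\Theta$ in the square $\theta_{[i]}$, depending only on that square, and put
\[
U=D(\theta)-D(\theta^*),\qquad Z=Y+U=Y'-D(\theta^*).
\]
By Lemma \ref{diff}, $|U|\le C2^{-n-i}=C2^{-l-M}$. Since $\xi$ is independent of $(Y,U)$,
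\begin{equation}\label{same}
\PP(Z_{[l]}\ne Y_{[l]})\le C2^{-M}.
\end{equation}

\emph{Step 1: two independence statements.} Let $\QQ$ be the law that agrees with $\PP$ on $\G_{l,i}$ and makes $\bar w',\widehat Y,\widehat\theta$ conditionally independent given $\G_{l,i}$, each with its original conditional law. It agrees with $\PP$ on $\mathcal H$. The relative entropy of $\PP$ with respect to $\QQ$ is $I_1+I_2$. By Pinsker's inequality,
\begin{equation}\label{pins}
|\EE f-\EE_\QQ f|\le2\zeta
\end{equation}
whenever $|f|\le1$ and $f$ is measurable with respect to $(\mathcal H,\widehat Y,\widehat\theta)$.

The chain rule also gives
\[
I(\widehat Y;\widehat\theta\mid\mathcal K,Y_{[l]})\le I(\widehat Y;\widehat\theta,\bar w'\mid\G_{l,i})\le\zeta^2.
\]
By the symmetry between $w$ and $w'$, the outer inequality holds with $Y'$ in place of $Y$. Now $D(\theta^*)$ is determined by $(\theta_{[i]},\bar w,\bar w')$. Replacing $\xi$ by $\xi-D(\theta^*)$ modulo $1$ preserves the joint law, and integer shifts only relabel the cells. Therefore
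\begin{equation}\label{second}
I(Z_{[l+2M]};\widehat\theta\mid\mathcal K,Z_{[l]})\le\zeta^2.
\end{equation}

\emph{Step 2: a test function.} Work on $\mathcal B$. All choices in this step are $\mathcal H$-measurable. Let $\Lambda$ be the value of $r\Delta_2$ at $\theta^*$. Since $n\le N-J/2$, the bound \eqref{Dsmall} says that $D=o(2^{-n})$ on the square. So Lemma \ref{diff} gives
\[
C^{-1}2^{-n-L}\le|\Lambda|\le C2^{-n},\qquad U=\Lambda\big(\pi_n(\theta)-\pi_n(\theta^*)\big)+o(2^{-l-M}).
\]
Let $\widehat\pi$ be the value of $\pi_n$ at the lower left corner of the square $\widehat\theta$. Then $|\widehat\pi-\pi_n(\theta)|\le C2^{-i-2M}\le2^{-i-m-2}$. The site is not thin. So, with $\PP_{l,i}$-probability greater than $\eta$, the variable $\widehat\pi$ is more than $2^{-i-m-2}$ away from its median. Hence there are two sets $A_-,A_+$ of values of $\widehat\theta$, each of $\PP_{l,i}$-probability at least $\eta/2$, on which $\widehat\pi$ lies in opposite half-lines at distance $2^{-i-m-2}$ from each other.

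Put $L'=L+m+C_3$ and $\delta=2^{-l-M-L'}$, where the integer constant $C_3$ is chosen so that $|\Lambda|2^{-i-m-2}\ge4\delta$. Take $M\ge L'$ large. Then $U$ differs from $\Lambda(\widehat\pi-\pi_n(\theta^*))$ by at most $C2^{-l-3M}+o(2^{-l-M})\le\delta$. After exchanging $A_-$ and $A_+$ if necessary, there is a number $u_0$ such that
\begin{equation}\label{gap}
U\le u_0-\delta\ \text{ if }\widehat\theta\in A_-,\qquad U\ge u_0+\delta\ \text{ if }\widehat\theta\in A_+.
\end{equation}

The site is not flat, so some value of $Y_{[l+M]}$ has $\PP_{l,i}$-probability greater than $2^{-(1-\eta)M}$. Hence some dyadic interval $[y,y+\delta)$ satisfies
\begin{equation}\label{heavy}
\PP_{l,i}\big(Y+\xi\in[y,y+\delta)\big)\ge2^{-(1-\eta)M-L'}.
\end{equation}
Choose $z\in2^{-l-2M}\mathbb Z\cap[y+u_0,\,y+u_0+\delta]$. Define
\[
\chi=\frac\eta2\left(\frac{\one_{A_-}(\widehat\theta)}{\PP_{l,i}(\widehat\theta\in A_-)}-\frac{\one_{A_+}(\widehat\theta)}{\PP_{l,i}(\widehat\theta\in A_+)}\right).
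\]
Outside $\mathcal B$ set $\chi=y=z=0$. Then $|\chi|\le1$ and $\EE_\QQ[\chi\mid\mathcal H]=0$. We estimate
\[
\Sigma=\EE\big[\chi\,\one_{\{Z+\xi<z\}}\big]
\]
from both sides.

\emph{Step 3: the lower bound.} Let $\chi^\pm$ be the positive and negative parts of $\chi$. By \eqref{gap},
\[
\chi\,\one_{\{Z+\xi<z\}}\ge\chi^+\one_{\{Y+\xi<y+\delta\}}-\chi^-\one_{\{Y+\xi<y\}}.
\]
The right side is measurable with respect to $(\mathcal H,\widehat Y,\widehat\theta)$. On $\mathcal B$, its conditional $\QQ$-expectation given $\mathcal H$ is $\eta/2$ times the probability in \eqref{heavy}. So \eqref{pins} gives
\[
\Sigma\ge\tfrac\eta2\,2^{-(1-\eta)M-L'}\,\PP(\mathcal B)-2\zeta.
\]

\emph{Step 4: the upper bound.} Write $z=z(Y_{[l]})$ and $\chi=\chi(Y_{[l]})$. Here, for each integer $x$, the variable $z(x)$ is $\mathcal K$-measurable and $\chi(x)$ is $(\mathcal K,\widehat\theta)$-measurable. Put
\begin{align*}
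g(x)&=\PP\big(Z+\xi<z(x)\mid\mathcal K,\ Z_{[l]}=x\big),\\
f(x)&=\chi(x)\big(\one_{\{Z+\xi<z(x)\}}-g(x)\big).
\end{align*}
We set $z(x),\chi(x),g(x)$ equal to zero wherever they are undefined. The indicator is determined by $\mathcal K$ and $Z_{[l+2M]}$. If $Z_{[l+2M]}$ and $\widehat\theta$ were conditionally independent given $(\mathcal K,Z_{[l]})$, then $f(Z_{[l]})$ would have mean zero. So \eqref{second} and Pinsker's inequality give $|\EE f(Z_{[l]})|\le2\zeta$. By \eqref{same},
\[
|\EE f(Y_{[l]})|\le2\zeta+C2^{-M}.
\]
Finally, $g(Y_{[l]})$ is $\mathcal H$-measurable, so $|\EE[\chi\,g(Y_{[l]})]|\le2\zeta$ by \eqref{pins}. Thus $\Sigma\le4\zeta+C2^{-M}$. Comparing this with Step 3 proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{few}}
Fix $L$ as in Lemma \ref{partner} and $m$ as in Lemma \ref{thin}. Choose $M$ so large, and then $\epsilon$ so small, that Lemmas \ref{main} and \ref{partner}(ii) give $\langle\PP(\mathcal B)\rangle\le\eta$ for large $k$. If a site is not flat, then it is thin, or $w,w'$ agree at level $n+L$, or $\mathcal B$ occurs. Since $e_{l,i}\le2m$,
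\[
\big\langle\EE[\one_{\{\text{not flat}\}}e_{l,i}]\big\rangle\le8\eta m+2m(2\eta+\eta)=14\eta m.
\]
Let $\Pi_l$ be the probability that no site $(l,i)$ is flat. By Lemma \ref{left}, the average of $\Pi_l$ over $l$ is at most $28\eta/\sigma+o(1)$.

For fixed $l$, the sequence $\mathsf H_{l,i}(Y_{[l+M]})$ is a nonnegative supermartingale in $i$, by concavity of entropy. Stopping it at the first flat site gives
\[
H(Y_{[l+M]}\mid\G_{l,i_0})\ge(1-\eta)M(1-\Pi_l).
\]
Put $\Psi(l)=H(Y_{[l]}\mid\xi,\theta_{[i_0]})$. The left side above is at most $\Psi(l+M)-\Psi(l)$. Summing over $N\le l<N+J$, we obtain for large $k$
\[
(1-30\eta/\sigma)\,MJ\le M\,\Psi(N+J+M)\le M\big(\Psi(N+J)+M\big).
\]
Since $30\eta/\sigma=3\alpha/20<\alpha/6$, this contradicts Lemma \ref{upper}. Proposition \ref{few}, and with it Proposition \ref{keyprop}, is proved. \qed

\section{The case of $K=K'$}\label{diagonal}

\begin{proof}[Proof of Theorem \ref{thm4}]
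Take a segment in $\{\F\in\mathcal S_m:\dim K>1/2\}$ along which only $\lambda_1$ varies, and let $\F'_\tau=\F_\tau$. The ratio $\log|\lambda_1|/\log|\lambda_2|$ has nonzero derivative, so Theorem \ref{thm3} applies with $(i,j)=(1,2)$. Fubini's theorem gives full measure, and robustness is an open condition.
\end{proof}

\begin{rem}
Theorem \ref{thm4} has no homogeneous analogue. For $1/4<a<1/3$ we have $\dim C_a>1/2$, but $C_a+C_a$ has dimension $\log3/\log(1/a)<1$. Theorem \ref{thm1} still shows that $C_a+rC_a$ contains an interval for almost every $r$.
\end{rem}

\end{document}
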